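\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\co}{\operatorname{co}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dfc}{\operatorname{def}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hN}{\widehat N}

\title{Stability of the Brunn-Minkowski inequality\\ with optimal dependence on the dimension}
\author{Claude}
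\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A,B\subset\R^n$ be measurable sets of equal volume, let $t\in(0,1/2]$, and suppose that $|tA+(1-t)B|\le(1+\delta)|A|$. We prove that, after a translation,
$$|A\triangle B|\le C\sqrt{n\delta/t}\,|A|$$
with a universal constant $C$, as soon as $\delta$ or $t$ is below a threshold depending only on $n$. The bound is optimal in $n$, $t$ and $\delta$ simultaneously. If one of the sets is convex, no threshold is needed, and this gives the optimal order of the constant in the quantitative anisotropic isoperimetric inequality. The proof couples two stochastic localizations. It also uses a linear estimate for the convex hull of $A$, which we establish with the optimal dependence on $t$.
\end{abstract}

\section{Introduction}

For measurable sets $A,B\subset\R^n$ of equal volume and $t\in(0,1)$, the Brunn-Minkowski inequality reads
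$$|tA+(1-t)B|\ge|A|.$$
Equality forces $A$ and $B$ to be translates of one convex set, up to null sets. The inequality contains the anisotropic isoperimetric inequality as the limit $t\to0$, and its functional form is the Pr\'ekopa-Leindler inequality.

The stability problem asks how far $A$ can be from a translate of $B$ when
\begin{equation}\label{hyp}
0<|A|=|B|<\infty\qquad\text{and}\qquad|tA+(1-t)B|\le(1+\delta)|A|.
\end{equation}
We measure this distance by
$$\alpha(A,B):=\min_{v\in\R^n}\frac{|A\triangle(B+v)|}{|A|}.$$
Figalli, Maggi and Pratelli \cite{FMP09,FMP10} proved $\alpha(A,B)\le c_n\sqrt{\delta/t}$ for convex sets and $t\le1/2$. Using optimal transport, Figalli, van Hintum and Tiba extended this to sets close to their convex hulls.

\begin{thm}[Figalli, van Hintum and Tiba \cite{OT}]\label{old}
For $n\in\mathbb N$ and $t\in(0,1/2]$ there are $c_n,d_{n,t},g_{n,t}>0$ with the following property. If \eqref{hyp} holds with $\delta<d_{n,t}$, and $|\co(A)\setminus A|+|\co(B)\setminus B|\le\gamma|A|$ with $\gamma<g_{n,t}$, then
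$$\alpha(A,B)\le c_n\sqrt{\frac{\delta+\gamma}{t}}.$$
\end{thm}

By a different method, the same authors \cite{BMStab} obtained $\alpha(A,B)\le c_n\sqrt{\delta/t}$ for arbitrary sets, again for $\delta<d_{n,t}$. The exponents of $\delta$ and $t$ are optimal. Neither argument gives a polynomial bound on $c_n$, and in both the admissible range of $\delta$ shrinks with $t$.

Our first result strengthens Theorem \ref{old}. The smallness assumptions disappear, only one set has to be close to its convex hull, $\gamma$ enters linearly, and the dimensional constant is $\sqrt n$.

\begin{thm}\label{near}
There is a universal constant $C$ such that the following holds for all $n\ge2$, $t\in(0,1/2]$ and $\delta,\gamma\ge0$. If $A,B\subset\R^n$ satisfy \eqref{hyp} and $\min\{|\co(A)\setminus A|,|\co(B)\setminus B|\}\le\gamma|A|$, then
$$\alpha(A,B)\le C\Big(\sqrt{\frac{n\delta}{t}}+\gamma\Big).$$
\end{thm}

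To treat arbitrary sets we need to bound $\gamma$. It is shown in \cite{BMStab} that both sets are within $t^{-cn^8}\delta|A|$ of their convex hulls when $\delta<d_{n,t}$. The correct power of $t$ is the subject of \cite[Conjecture 14.1]{BMStab}. We determine it for the set carrying the smaller weight.

\begin{thm}\label{linear}
For $n\ge2$ there are $c_n,d_n>0$ such that, if $t\in(0,1/2]$ and \eqref{hyp} holds with $\delta\le d_nt$, then
$$|\co(A)\setminus A|\le c_n\frac{\delta}{t}|A|.$$
\end{thm}

The factor $t^{-1}$ is needed, as one sees by taking for $B$ a cube and for $A$ a slightly larger cube with a hole. Together these estimates lead to the main result of the paper.

\begin{thm}\label{main}
There are a universal constant $C$ and constants $d_n>0$, $n\ge2$, such that the following holds. Let $t\in(0,1/2]$ and let $A,B\subset\R^n$ be measurable sets satisfying \eqref{hyp}. If $\min\{\delta,t\}\le d_n$, then
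\begin{equation}\label{goal}
\alpha(A,B)\le C\sqrt{\frac{n\delta}{t}}.
\end{equation}
\end{thm}

Only the value of $C$ in \eqref{goal} can be improved. Let $m=\lfloor n/2\rfloor$ and $0<r\le1/m$, and consider the boxes
$$A=[0,1+r]^m\times[0,1]^{n-m},\qquad B=[0,1]^m\times[0,1+r]^m\times[0,1]^{n-2m}.$$
Then \eqref{hyp} holds with $\delta=2mtr^2$, while $\alpha(A,B)=2(1-(1+r)^{-m})\ge mr=\sqrt{m\delta/(2t)}$.

Since $\alpha\le2$ always, Theorem \ref{main} removes the smallness assumption from the estimate of \cite{BMStab}.

\begin{cor}\label{all}
For all $n\ge2$, $t\in(0,1/2]$ and $\delta\ge0$, condition \eqref{hyp} implies $\alpha(A,B)\le c_n\sqrt{\delta/t}$.
\end{cor}

Letting $t\to0$ in Theorem \ref{near} gives the next statement. Here $P_K(E)=\int_{\partial^*E}h_K(\omega)$, where $h_K$ is the support function of $K$ and $\omega$ is the outer unit normal of $E$.

\begin{cor}\label{wulff}
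If $K\subset\R^n$ is a convex body and $E$ is a set of finite perimeter with $|E|=|K|$, then
$$\alpha(K,E)\le Cn\sqrt{\frac{P_K(E)}{n|K|}-1}.$$
\end{cor}

The boxes above show that the factor $n$ is optimal. The constant in \cite{FMP10} is of order $n^{8.5}$.

We do not prove \eqref{goal} without any threshold. It remains open when $t$ and $\delta$ both exceed $d_n$ and neither set is close to its convex hull. In that range we only have Corollary \ref{all}.

Stability for arbitrary sets began with the qualitative theorem of Christ \cite{Christ} and the quantitative one of Figalli and Jerison \cite{FJ}; see \cite{OT,BMStab} for a full account. Barchiesi and Julin \cite{BJ} obtained the sharp exponents when one set is convex. Sharp stability for the Pr\'ekopa-Leindler inequality is due to Figalli, van Hintum and Tiba \cite{PL}, with a second proof by Machado and Ramos \cite{MR}. When one function is log-concave, the dimensional constants in these two papers are $n^{O(n)}$ and $e^{O(n)}$.

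The dependence on $n$ has mostly been studied for two convex bodies and $t=1/2$, in the form $\alpha(A,B)^2\le C(n)\,\delta/n$. Segal \cite{Segal} reached $C(n)=O(n^7)$. Harutyunyan \cite{Har} reached $O(n^6)$ and conjectured that $n^2$ is the right order. Kolesnikov and Milman \cite{KM} obtained $O(n^{5.5})$, which becomes $O(n^5)$ with the recent solution of the Kannan-Lov\'asz-Simonovits conjecture \cite{BKL}. Theorem \ref{near} gives the conjectured order $n^2$, and allows one of the two sets to be arbitrary.

Kolesnikov and Milman also showed that $L^p$-Minkowski inequalities with $p<1$ yield stability estimates for symmetric convex bodies. Such inequalities are now available for all centered bodies, by work of Liu, Sun and Xiong \cite{LSX} that extends the proof of the logarithmic Brunn-Minkowski inequality in \cite{OAI}. We use them as an input, together with Letwin's variance bound for quadratic forms \cite{Letwin}. Both are recent preprints. They are stated below and are not used in the proof of Theorem \ref{linear}.

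\subsection{Notation and conventions}

The letter $C$ denotes universal constants, and $c_n,d_n$ denote constants depending only on $n$; their values may change between occurrences. We write $|\cdot|$ for outer Lebesgue measure, $\mathbb B$ for the closed unit ball, and $E^{+k}=E+\dots+E$ for a $k$-fold sumset. Symmetric matrices are ordered by $\preceq$, and $\|x\|_P^2=\ip{Px}{x}$ for $P\succeq0$. For a probability measure with density $f$ we put $\Ent=\int f\log f$. The \emph{drift} of an It\^o process is the coefficient of $ds$ in its differential.

\subsection{Overview of the proof}

To prove Theorem \ref{near} we replace the transport map by a random coupling. We run Eldan's stochastic localization \cite{Eldan} on $A$ and on $B$ with the same Brownian motion. This produces uniform points $X\in A$ and $Y\in B$, and the Pr\'ekopa-Leindler inequality bounds the fluctuations of $X-Y$. Sharing the noise in this way goes back to the stochastic proofs of Borell \cite{Borell} and Lehec \cite{Lehec}. It was used for stability in transport or entropy distances by Eldan \cite{Eldan} and by Eldan and Mikulincer \cite{EM}.

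We drive both localizations by the inverse of the \emph{average} of the two covariance matrices. The difference of the covariances is then an exact martingale, up to an exponential factor, and we obtain an affine invariant estimate that needs no convexity. To reach the symmetric difference we show that $Y$, shifted by a vector chosen early in the process, rarely leaves $\co(A)$. Convexity of $\co(A)$ reduces this to one boundary layer estimate for each unit of time, and the main terms in these estimates decay geometrically.

For Theorem \ref{linear} we use the subdivision of simplices at central points from \cite{BMStab}, with two changes. Following Ruzsa \cite{Ruzsa}, we apply Pl\"unnecke's inequality to get a qualitative statement that is uniform in $t$. We also split along all facets of $\co(A)$ at once, so that the number of vertices plays no role.

\subsection{Outline of the proof of Theorem \ref{main}}

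Let $|A|=1$, let $\varepsilon$ be of order $\delta/t$, and put $q=\sqrt{\varepsilon/n}$.
\begin{enumerate}
\setcounter{enumi}{-1}
\item Reduce to compact sets for which $K=\co(A)$ is a simplicial polytope.
\item Construct the coupling. The increments of the martingale $D_s=\EE[X-Y\mid\cF_s]$ have total energy $O(\varepsilon)$, measured against the current covariance (Proposition \ref{coupling}).
\item Show that, outside an event of probability $O(nq+\gamma)$, the localized covariances of $A$, $B$ and $K$ stay comparable. The weight of $\partial K$ then decays like $ne^{-s/4}$ (Proposition \ref{stopping}).
\item Bound the mass of a boundary layer of $K$ by the square root of this weight (Proposition \ref{layer}).
\item Deduce that $\PP(Y+D_q\notin K)=O(nq+\gamma)$, which gives Theorem \ref{near}.
\item Prove that $\gamma=O_n(\varepsilon)$ if $\varepsilon$ is small, and that $\gamma=O(\varepsilon)$ if $\varepsilon\le1$ is bounded below and $t$ is small (Propositions \ref{hull} and \ref{simplex}).
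\end{enumerate}

\section{Initial reduction}

\subsection{Setup}

\begin{defn}
A pair $(A,B)$ is \emph{balanced} if $A$ and $B$ are compact and $|A|=|B|>0$. Its \emph{deficit} is $\dfc(A,B)=|tA+(1-t)B|-|A|\ge0$. A balanced pair is \emph{polytopal} if $\co(A)$ is a simplicial polytope.
\end{defn}

The vertices of $\co(A)$ then belong to $A$.

\subsection{Proposition}

\begin{prop}\label{reduction}
Let $t\in(0,1)$ and let $A,B$ satisfy \eqref{hyp}. There are polytopal pairs $(A_j,B_j)$ with
$$|A_j\triangle A|+|B_j\triangle B|\to0,\qquad|\co(A_j)|\to|\co(A)|,\qquad\limsup_j|tA_j+(1-t)B_j|\le(1+\delta)|A|.$$
\end{prop}

The quantity $\alpha$ is continuous under such approximations. Hence, after halving the thresholds $d_n$, it is enough to prove Theorems \ref{near}, \ref{linear} and \ref{main} for polytopal pairs of volume one. For Theorem \ref{near} we allow all $t\in(0,1)$, so that we may assume that $A$ is the set close to its convex hull.

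\subsection{Proof of Proposition \ref{reduction}}

Choose compact sets $A'\subset A$ and $B'\subset B$ of nearly full volume. After adding finitely many points of $A$ to $A'$, the volume of $\co(A')$ is as close to $|\co(A)|\in(0,\infty]$ as we wish. Put $A''=A'+h\mathbb B$. By compactness, the volumes of $A''$, $\co(A'')$ and $tA''+(1-t)B'$ tend to the corresponding volumes for $A'$ as $h\to0$.

Cover $A'$ by the interiors of finitely many simplices lying in the interior of $A''$, and perturb their vertices into a set $F$ in general position. Then $A''\cap\co(F)$ contains $A'$, and its convex hull is the simplicial polytope $\co(F)$. Finally, equalize the volumes of this set and $B'$ by intersecting the larger with a closed half-space, and restore the points of $F$ if they were removed.\qed

\section{Intermediate propositions}

We first define the coupling. Fix $t\in(0,1)$ and a polytopal pair with $|A|=|B|=1$. Put $K=\co(A)$ and $H=tA+(1-t)B$, and fix $\varepsilon>0$ with
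$$\varepsilon\ge\frac{2\log|H|}{t(1-t)}.$$
For a compact set $E$ of positive volume, $\theta\in\R^n$ and a symmetric matrix $Q$, let
$$Z_E(\theta,Q)=\int_Ee^{\ip\theta x-\frac12\ip{Qx}x}\,dx,$$
and let $\mu^E_{\theta,Q}$ be the probability measure on $E$ with density proportional to this integrand. Given $(\theta,\theta',Q)$, we use the following names.
\begin{center}
\begin{tabular}{ccc}
measure&barycenter&covariance\\\hline
$\mu=\mu^A_{\theta,Q}$&$a$&$U$\\
$\nu=\mu^B_{\theta',Q}$&$b$&$V$\\
$\pi=\mu^K_{\theta,Q}$&$z$&$\Sigma$
\end{tabular}
\end{center}
We also set
$$S=\tfrac12(U+V),\quad G=S^{-1},\quad D=a-b,\quad N=U-V,\quad\hN=G^{1/2}NG^{1/2},$$
$$M=1/\pi(A),\qquad\kappa=n-\tr(Q\Sigma).$$
Note that $G\preceq2U^{-1}$ always, and that
\begin{equation}\label{good}
S\preceq2U\qquad\text{if }\|\hN\|_{op}\le1.
\end{equation}
For $Q\succeq0$ the Brascamp-Lieb variance inequality \cite{BL} gives $Q\preceq\Sigma^{-1}$, so that $\kappa\ge0$.

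Let $W$ be a standard Brownian motion in $\R^n$ with filtration $(\cF_s)$. Starting from $(0,0,0)$, we solve
\begin{equation}\label{sde}
d\theta=Ga\,ds+G^{1/2}dW,\qquad d\theta'=Gb\,ds+G^{1/2}dW,\qquad dQ=G\,ds.
\end{equation}
All the objects above become processes indexed by $s$.

\subsection{Propositions}

\begin{prop}\label{coupling}
The system \eqref{sde} has a solution for all $s\ge0$, and $\EE\Ent(\nu_s)\le ns$. There are random vectors $X,Y$ whose conditional laws given $\cF_s$ are $\mu_s,\nu_s$. Moreover, there is a continuous nonnegative supermartingale $\Psi$ with $\Psi_0\le\varepsilon$, and
\begin{enumerate}[(i)]
\item $\tr(Q_sN_sG_sN_s)\le3\Psi_s$ for all $s$, almost surely;
\item $\EE\int_0^\infty\|\hN_s\|_{HS}^2\,ds\le3\varepsilon$;
\item $\EE\|X-Y-D_s\|_{Q_s}^2\le\varepsilon$ for every $s$.
\end{enumerate}
\end{prop}

For the next statement put
$$q=\sqrt{\varepsilon/n},\qquad L=\lceil8\log(1/q)\rceil,\qquad T=q+L,$$
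$$\tau_1=\inf\{s\ge0:M_s\ge2\},\qquad\tau=\tau_1\wedge\inf\{s\ge q:\|\hN_s\|_{op}\ge1\}.$$

\begin{prop}\label{stopping}
Suppose that $nq\le1/24$ and $|K\setminus A|\le\gamma\le1/2$. Then
\begin{enumerate}[(i)]
\item $\PP(\tau\le T)\le C(nq+\gamma)$;
\item $\EE[\kappa_s\one_{\tau>s}]\le2ne^{-(s-q)/4}$ for $s\ge q$;
\item $\EE\big[\|D_{s+1}-D_s\|^2_{\Sigma_{s+1}^{-1}}\one_{\tau>s+1}\big]\le C\varepsilon$ for $s\ge q$.
\end{enumerate}
\end{prop}

\begin{prop}\label{layer}
Let $K$ be a polytope and $\pi=\mu^K_{\theta,Q}$ with $Q\succeq0$, and define $\Sigma$ and $\kappa$ as above. For $P\succeq0$ put $\cE=P^{1/2}\mathbb B$ and $\lambda=\tr(\Sigma^{-1}P)$. Then
$$\pi(\{x:x+\cE\not\subset K\})\le C\sqrt{\kappa\lambda}+\lambda.$$
\end{prop}

The last two propositions do not involve the coupling.

\begin{prop}\label{hull}
For $n\ge2$ and $\eta\in(0,1]$ there are $t_0(n,\eta)\in(0,1/2]$ and $d(n,\eta)>0$ such that every balanced pair satisfying \eqref{hyp} with $t\in(0,1/2]$ has the following properties.
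\begin{enumerate}[(i)]
\item If $\delta\le t\le t_0(n,\eta)$, then $|\co(A)|\le(1+\eta)e^{\delta/t}|A|$.
\item If $\delta\le d(n,\eta)\,t$, then $|\co(A)|\le(1+\eta)|A|$.
\end{enumerate}
\end{prop}

\begin{prop}\label{simplex}
Let $t,\beta\in(0,1/2]$. If $(A,B)$ is balanced, $\sigma=\co(A)$ is a simplex and $|A|\ge\beta|\sigma|$, then
$$|\sigma\setminus A|\le\frac{c_n}{\beta t}\dfc(A,B).$$
\end{prop}

\subsection{Auxiliary lemmas}

Besides the classical inequalities already mentioned, we quote four results.

\begin{thm}[{Letwin \cite[Theorem 1.2]{Letwin}}]\label{letwin}
If $\pi$ is an isotropic log-concave probability measure and $P$ is a symmetric matrix, then $\Var_\pi\ip{Px}x\le8\|P\|_{HS}^2$.
\end{thm}

\begin{thm}[{Liu, Sun and Xiong \cite[Theorem 1.5]{LSX}}]\label{lsx}
Let $n\ge2$ and $p>0$. Let $K,K'\subset\R^n$ be convex bodies such that $K$ has its centroid at the origin and $K'$ contains the origin in its interior. With $\mathcal V(K')=\min_{\xi}\int_{K'}e^{-\ip\xi x}dx$ and $\omega$ the outer unit normal of $K$,
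$$\frac1n\int_{\partial K}h_{K'}(\omega)^ph_K(\omega)^{1-p}\ge|K|^{1-p/n}\,\mathcal V(K')^{p/n}.$$
\end{thm}

\begin{thm}[Figalli and Jerison \cite{FJ}]\label{fj}
For $n\ge2$, $t_0\in(0,1/2]$ and $\eta>0$ there is $d>0$ such that \eqref{hyp} with $t\in[t_0,1/2]$ and $\delta\le d$ implies $|\co(A)|\le(1+\eta)|A|$.
\end{thm}

\begin{thm}[Pl\"unnecke's inequality, see \cite{Petridis}]\label{plun}
If $I,J\subset\mathbb Z^n$ are finite and nonempty, $\#(I+J)\le\Lambda\,\#I$ and $k\ge1$, then $\#(I'+J^{+k})\le\Lambda^k\,\#I'$ for some nonempty $I'\subset I$.
\end{thm}

We will also need five lemmas.

\begin{lem}\label{facets}
Let $K$ be a polytope and let $\pi=\mu^K_{\theta,Q}$, $Q\succeq0$, have density $\rho$, barycenter $z$ and covariance $\Sigma$. For each facet $F_i$ let $\omega_i$ be its outer unit normal, $m_i=\int_{F_i}\rho$, and $h_i=h_K(\omega_i)-\ip z{\omega_i}$. Then
$$\sum_im_ih_i=n-\tr(Q\Sigma)\qquad\text{and}\qquad\sum_i\frac{m_i}{h_i}\,\omega_i\omega_i^T\preceq\Sigma^{-1}.$$
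\end{lem}

\begin{lem}\label{third}
Let $\pi$ be a log-concave probability measure with covariance $\Sigma\succ0$. Let $\mu\le2\pi$ be a probability measure with barycenter $a$ and covariance $U$. Then $\Sigma/48\preceq U\preceq2\Sigma$. Moreover, if $\Gamma\Gamma^T\preceq2U^{-1}$, then the matrices
$$R_j=\int\ip{x-a}{\Gamma e_j}\,(x-a)(x-a)^T\,d\mu$$
satisfy $\sum_jR_jU^{-1}R_j\preceq CU$.
\end{lem}

\begin{lem}\label{moment}
Let $\mathcal M$ be a bounded martingale of symmetric $n\times n$ matrices with $\mathcal M_0=0$, $d\mathcal M=\sum_jR_j\,dW_j$ and $\sum_jR_j^2\preceq\Lambda\,\mathrm{Id}$. Then $\EE\tr\mathcal M_s^6\le15n(\Lambda s)^3$.
\end{lem}

\begin{lem}[cf.\ Ruzsa \cite{Ruzsa}]\label{ruzsa}
If $E,F\subset\R^n$ are nonempty compact sets, $|F|=1$ and $|E+F|\le\Lambda$, then $|E^{+k}|^{1/n}\le\Lambda^{k/n}-1$ for all $k\ge1$.
\end{lem}

\begin{lem}\label{split}
Let $(A,B)$ be balanced, and let $\ell_1,\dots,\ell_m$ be affine functions with distinct gradients. Put $\Pi_i=\{\ell_i=\max_j\ell_j\}$ and $I=\{i:|A\cap\Pi_i|>0\}$. Then there are sets $B_i\subset B$ such that the pairs $(A\cap\Pi_i,B_i)$, $i\in I$, are balanced and
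$$\sum_{i\in I}\dfc(A\cap\Pi_i,B_i)\le\dfc(A,B).$$
\end{lem}

We use Lemma \ref{split} for two kinds of partitions. One is the partition into two half-spaces. The other consists of the cones over the facets $F$ of a polytope from an interior point $o$; here $\ell_F$ vanishes at $o$ and equals $1$ on $F$.

\subsection{Proofs of propositions}

\subsubsection{Proof of Proposition \ref{coupling}}

The coefficients of \eqref{sde} are smooth, so a solution exists up to an explosion time. Suppose that $d\vartheta=Gm\,ds+G^{1/2}dW$, and let $e$ be the barycenter of $\mu^E_{\vartheta,Q}$. In It\^o's formula for $\log Z_E$ the covariance terms cancel, leaving
\begin{equation}\label{logZ}
d\log Z_E(\vartheta,Q)=\tfrac12\big(\|m\|_G^2-\|e-m\|_G^2\big)\,ds+\ip e{G^{1/2}dW}.
\end{equation}
Let $p_s(x)=e^{\ip{\theta_s}x-\frac12\ip{Q_sx}x}/Z_A(\theta_s,Q_s)$ for $x\in\R^n$. From \eqref{logZ} we get the usual equations
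\begin{equation}\label{loc}
dp(x)=p(x)\ip{x-a}{G^{1/2}dW},\qquad da=UG^{1/2}dW,\qquad dU=\sum_jR_j\,dW_j-UGU\,ds,
\end{equation}
where $R_j$ is as in Lemma \ref{third} with $\Gamma=G^{1/2}$. The same equations hold for $\nu$.

The process $\Ent(\mu_s)$ is nonnegative, starts at $0$, and has drift $\frac12\tr(UG)\le n$. It is therefore almost surely bounded on bounded time intervals before the explosion time. Since Gaussians maximize entropy, $\det U\ge(2\pi e)^{-n}e^{-2\Ent(\mu)}$. As $U$ is bounded above, $G\preceq2U^{-1}$ stays bounded on such intervals, and there is no explosion. The same drift bound for $\nu$ gives $\EE\Ent(\nu_s)\le ns$.

Substituting $U=S+N/2$ and $V=S-N/2$ gives
$$UGU-VGV=2N,\qquad\tfrac12(UGU+VGV)=S+\tfrac14NGN.$$
These matrices are bounded, as are $N$ and $S$. Hence, for $r\ge s$,
\begin{equation}\label{mart}
\EE[N_r\mid\cF_s]=e^{-2(r-s)}N_s,\qquad\EE[S_r\mid\cF_s]\preceq e^{-(r-s)}S_s.
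\end{equation}
In particular $U_s,V_s\to0$ in $L^1$. Let $X,Y$ be the limits of the bounded martingales $a_s,b_s$. For continuous $\phi$, the bounded martingale $\int\phi\,d\mu_s$ tends to $\phi(X)$. So $\mu_s$ is the conditional law of $X$, and likewise $\nu_s$ is that of $Y$.

The block matrix $\left(\begin{smallmatrix}S&N\\N&NGN\end{smallmatrix}\right)$ is positive semidefinite. Taking its conditional expectation and then a Schur complement, we deduce from \eqref{mart} that
\begin{equation}\label{jensen}
\EE[N_rG_rN_r\mid\cF_s]\succeq e^{-3(r-s)}N_sG_sN_s.
\end{equation}

Now put $\xi=\theta-\theta'$ and $\zeta=t\theta+(1-t)\theta'$, and define
$$\Psi=\frac2{t(1-t)}\log\frac{Z_H(\zeta,Q)}{Z_A(\theta,Q)^tZ_B(\theta',Q)^{1-t}}+2\ip\xi D-\|D\|_Q^2.$$
Clearly $\Psi_0\le\varepsilon$. We claim that $\Psi\ge0$. For $u=tx+(1-t)y$ we have the identity
\begin{align*}
\ip\zeta u-\tfrac12\|u\|_Q^2={}&t\big(\ip\theta x-\tfrac12\|x\|_Q^2\big)+(1-t)\big(\ip{\theta'}y-\tfrac12\|y\|_Q^2\big)\\
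&+t(1-t)\big(\tfrac12\|x-y\|_Q^2-\ip\xi{x-y}\big).
\end{align*}
With $w=QD-\xi$, the last bracket is at least $\ip w{x-y}-\frac12\|D\|_Q^2$. The Pr\'ekopa-Leindler inequality, followed by Jensen's inequality, gives
\begin{align*}
Z_H(\zeta,Q)\,e^{\frac12t(1-t)\|D\|_Q^2}&\ge Z_A(\theta+(1-t)w,Q)^t\,Z_B(\theta'-tw,Q)^{1-t}\\
&\ge Z_A(\theta,Q)^t\,Z_B(\theta',Q)^{1-t}\,e^{t(1-t)\ip wD}.
\end{align*}
This is the claim.

By \eqref{logZ}, the first term of $\Psi$ has drift at most
$$\frac{\|ta+(1-t)b\|_G^2-t\|a\|_G^2-(1-t)\|b\|_G^2}{t(1-t)}=-\|D\|_G^2.$$
We have $d\xi=GD\,ds$ and $dD=NG^{1/2}dW$. So $2\ip\xi D$ has drift $2\|D\|_G^2$, and $\|D\|_Q^2$ has drift $\|D\|_G^2+\tr(QNGN)$. Altogether the drift of $\Psi$ is at most $-\tr(QNGN)$. Since $\Psi\ge0$, it is a supermartingale, and
\begin{equation}\label{energy}
\EE\Big[\int_s^\infty\tr(Q_rN_rG_rN_r)\,dr\,\Big|\,\cF_s\Big]\le\Psi_s.
\end{equation}

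We may replace $Q_r$ by the smaller matrix $Q_s$ in \eqref{energy}. Then It\^o's isometry gives (iii), and \eqref{jensen} gives (i) for each $s$, hence for all $s$ by continuity. For (ii), take $s=0$ in \eqref{energy}, write $Q_r=\int_0^rG_u\,du$, and use \eqref{jensen} again:
$$\varepsilon\ge\int_0^\infty\EE\int_u^\infty\tr(G_uN_rG_rN_r)\,dr\,du\ge\frac13\int_0^\infty\EE\tr(G_uN_uG_uN_u)\,du.$$
The last trace equals $\|\hN_u\|_{HS}^2$.\qed

\subsubsection{Proof of Proposition \ref{stopping}}

We have $M_s=\int_Kp_s$, so $dM=M\ip{z-a}{G^{1/2}dW}$. Thus $M-1$ is a nonnegative local martingale starting at $|K\setminus A|$, and $\PP(\tau_1<\infty)\le\gamma$. Up to time $\tau_1$ we have $\mu_s\le2\pi_s$, so Lemma \ref{third} applies.

\smallskip
\emph{Proof of (i).} We first show that $U$ changes little in time $2q$. For an integer $0\le k\le T/q$ and $s\in[kq,(k+2)q]$, put $\widehat U_s=U_{kq}^{-1/2}U_sU_{kq}^{-1/2}$. Stop this process as soon as $\|\widehat U_s-\mathrm{Id}\|_{op}=1/2$ or $s\ge\tau_1$. Let $\Omega_k$ be the event that the first condition occurs.

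Before stopping, the drift of $\widehat U$ has operator norm at most $3$, because $UGU\preceq2U$. Its total contribution is at most $6q\le1/4$. By Lemma \ref{third}, the coefficients $\widehat R_j$ of the martingale part satisfy
$$\sum_j\widehat R_j^2\preceq\tfrac32\sum_j\widehat R_j\widehat U^{-1}\widehat R_j\preceq C\,\mathrm{Id}.$$
On $\Omega_k$ the martingale part reaches operator norm $1/4$. Lemma \ref{moment} therefore gives $\PP(\Omega_k)\le Cnq^3$. Since $qT\le C$, we get $\PP(\bigcup_k\Omega_k)\le Cnq$.

Recall that $\varepsilon/q=nq$. By Proposition \ref{coupling}, each of the events
$$\int_0^\infty\|\hN_s\|_{HS}^2\,ds>\frac q2\qquad\text{and}\qquad\sup_s\Psi_s\ge\frac q{100}$$
has probability at most $100nq$. Suppose that neither occurs, that no $\Omega_k$ occurs, and that $\tau_1=\infty$. Let $s\in[q,T]$. The times $u\in[s-q,s]$ with $\|\hN_u\|_{op}\le1$ have measure at least $q/2$. For such $u$, by \eqref{good} and the previous paragraph,
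$$S_u\preceq2U_u\preceq6U_s\preceq12S_s.$$
Hence $Q_s\succeq\frac q{24}G_s$. Proposition \ref{coupling}(i) now gives $\frac q{24}\|\hN_s\|_{HS}^2\le\frac{3q}{100}$, so $\|\hN_s\|_{op}^2\le0.72$. Thus $\tau>T$.

\smallskip
\emph{Proof of (ii).} Put $d\widetilde W=dW-G^{1/2}(z-a)\,ds$. Then $d\theta=Gz\,ds+G^{1/2}d\widetilde W$, so $\pi$ satisfies \eqref{loc} with $z,\Sigma,\widetilde W$ in place of $a,U,W$. Consequently
$$d\kappa=-\tr\big(G(\Sigma-\Sigma Q\Sigma)\big)\,ds+\ip g{d\widetilde W}$$
for some process $g$. In $d(M\kappa)$ the covariation of $M$ and $\kappa$ cancels the drift of $\widetilde W$. So $M\kappa$ has drift $-M\tr(G(\Sigma-\Sigma Q\Sigma))$, which is nonpositive because $Q\preceq\Sigma^{-1}$.

On $[q,\tau)$ we have $G\succeq\frac12U^{-1}\succeq\frac14\Sigma^{-1}$, so there the drift is at most $-M\kappa/4$. Thus $M_s\kappa_s\exp(\frac14(s\wedge\tau-q)_+)$ is a nonnegative supermartingale. It starts at $nM_0\le2n$, and $M\ge1$. This proves (ii).

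\smallskip
\emph{Proof of (iii).} For $r\ge s$ let $J_r=D_r-D_s$ and $\Phi_r=\|J_r\|_{U_r^{-1}}^2$. By It\^o's formula and \eqref{loc}, the drift of $\Phi$ is
$$\sum_j\big\|NG^{1/2}e_j-R_jU^{-1}J\big\|_{U^{-1}}^2+\|J\|_G^2.$$
On $[s,\tau)$ we have $U^{-1}\preceq2G\preceq4U^{-1}$. By Lemma \ref{third}, the drift is then at most
$$2\tr(U^{-1}NGN)+C\Phi\le4\|\hN\|_{HS}^2+C\Phi.$$
Apply It\^o's formula to $e^{-C(r-s)}\Phi_r$ stopped at $\tau$, and use Fatou's lemma and Proposition \ref{coupling}(ii). This gives $\EE[\Phi_{s+1}\one_{\tau>s+1}]\le12e^C\varepsilon$. Since $\Sigma^{-1}\preceq2U^{-1}$ before $\tau$, we obtain (iii).\qed

\subsubsection{Proof of Proposition \ref{layer}}

We use the notation of Lemma \ref{facets} and put $\beta=\sum_im_i\|\omega_i\|_P$. That lemma and the Cauchy-Schwarz inequality give
\begin{equation}\label{beta}
\beta\le\Big(\sum_im_ih_i\Big)^{1/2}\Big(\sum_i\frac{m_i}{h_i}\|\omega_i\|_P^2\Big)^{1/2}\le\sqrt{\kappa\lambda}.
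\end{equation}
We may assume that $\beta,\lambda\le1$. Then $\|w\|_Q^2\le\|w\|_{\Sigma^{-1}}^2\le\lambda\le1$ for all $w\in\cE$.

Let $g(x)=\theta-Qx=\nabla\log\rho(x)$. Under $\pi$ it has mean $\sum_im_i\omega_i$, by the divergence theorem, and covariance $Q\Sigma Q\preceq\Sigma^{-1}$. Therefore
$$\pi(\|g\|_P>1)\le\int\|g\|_P^2\,d\pi\le\beta^2+\lambda.$$

For each $i$ choose $w_i\in\cE$ with $\ip{w_i}{\omega_i}=\|\omega_i\|_P$. Suppose that $x\in K$ and $x+\cE\not\subset K$, and let $r<1$ be maximal with $x+r\cE\subset K$. Then $x+r\cE$ touches some facet $F_i$, and $x+rw_i\in F_i$. If also $\|g(x)\|_P\le1$, then
$$\log\rho(x+rw_i)=\log\rho(x)+r\ip{w_i}{g(x)}-\tfrac12r^2\|w_i\|_Q^2\ge\log\rho(x)-\tfrac32.$$
Integrating over the prisms $F_i-[0,1]w_i$, we find that these points $x$ have total mass at most $e^{3/2}\beta$. Together with \eqref{beta}, this proves the proposition.\qed

\begin{rmk}
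Theorem \ref{lsx} enters the paper only through \eqref{beta}. The elementary inequality $\|\omega_i\|_\Sigma\le Ch_i$ gives instead $\beta\le C\kappa\sqrt\lambda\le C\sqrt{n\kappa\lambda}$. So without Theorem \ref{lsx} the proofs yield Theorems \ref{near} and \ref{main} with $n$ in place of $\sqrt n$.
\end{rmk}

\subsubsection{Proof of Proposition \ref{hull}}

Assume $|A|=1$ and $\delta\le t$. Put $r=t/(1-t)\in[t,2t]$ and $A_k=\frac1kA^{+k}$. We have $|rA+B|\le(1+r)^n(1+\delta)\le e^{nr+\delta}$. With $x=kr+k\delta/n$, Lemma \ref{ruzsa} gives $kr|A_k|^{1/n}\le e^x-1\le xe^x$. Hence
\begin{equation}\label{Ak}
|A_k|\le\Big(1+\frac\delta{nr}\Big)^ne^{nx}\le\exp\Big(\frac\delta t+3nkt\Big).
\end{equation}

Choose $\eta'\in(0,1]$ with $(1+\eta')e^{\eta'}\le1+\eta$. Let $d'$ be given by Theorem \ref{fj} for the parameters $1/2$ and $\eta'$. Choose an integer $J$ with $e^{2/J}\le1+d'$, and put $t_0=\eta'/(3n2^J)$.

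Let $t\le t_0$. By \eqref{Ak}, $|A_{2^J}|\le e^2$. So $|A_{2k}|\le(1+d')|A_k|$ for some $k=2^j$ with $0\le j<J$. Now $A_{2k}=\frac12A_k+\frac12A_k$ and $\co(A_k)=\co(A)$. Theorem \ref{fj} and \eqref{Ak} give
$$|\co(A)|\le(1+\eta')|A_k|\le(1+\eta)e^{\delta/t},$$
which is (i). Part (ii) follows from (i) with $\eta/3$ when $t\le t_0(n,\eta/3)$, and from Theorem \ref{fj} for larger $t$.\qed

\subsubsection{Proof of Proposition \ref{simplex}}

Put $\lambda_0=1/(2n+2)$ and $\eta_0=2^{-n}\lambda_0$. Call a point of a simplex $\sigma'$ \emph{central} if all its barycentric coordinates are at least $\lambda_0$. The central points have volume $2^{-n}|\sigma'|$. Call $\sigma'$ \emph{full} if $|\sigma'\setminus A|<\eta_0|\sigma'|$. A full simplex thus has a central point belonging to $A$.

Starting from $\sigma$, subdivide every full simplex into $n+1$ simplices at such a point, and repeat. Simplices that are not full are left undivided and called \emph{terminal}. All vertices that appear lie in $A$. Each child has at least a fraction $\lambda_0$ of the volume of its parent, so $A$ has density at least $1/2$ in it.

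A terminal simplex $\sigma'$ therefore satisfies $\beta|\sigma'|\le|A\cap\sigma'|\le(1-\eta_0)|\sigma'|$ and $\co(A\cap\sigma')=\sigma'$. By Proposition \ref{hull}(ii), every balanced pair $(A\cap\sigma',B')$ has deficit at least $d(n,\eta_0)\,t\beta|\sigma'|$. Applying Lemma \ref{split} at each subdivision, through any finite number of generations, we conclude that
$$\sum_{\sigma'\text{ terminal}}|\sigma'|\le\frac{\dfc(A,B)}{d(n,\eta_0)\,t\beta}.$$

It remains to see that the terminal simplices cover almost all of $\sigma\setminus A$. Take a uniform point $x\in\sigma$ and follow the chain of simplices containing it. Each step replaces one of the vertices, labelled $0,\dots,n$, and each label has conditional probability at least $\lambda_0$. Almost surely, either the chain ends or it contains infinitely many runs in which the labels $0,1,\dots,n$ are replaced in this order.

If such a run starts from $\sigma'$ with last vertex $v_n$, then all its new vertices lie in $\lambda_0v_n+(1-\lambda_0)\sigma'$. So the run shrinks the diameter by a factor $1-\lambda_0$. Hence, for almost every $x$ with an infinite chain, the vertices converge to $x$. As $A$ is closed, such an $x$ lies in $A$.\qed

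\subsection{Proofs of lemmas}

\subsubsection{Proof of Lemma \ref{facets}}

The identity is the divergence theorem for the vector field $(x-z)\rho(x)$.

For the inequality, first let $K$ be any convex body of dimension at least two, with centroid at the origin, whose uniform measure has covariance $\Sigma$. Letting $p\to0$ in Theorem \ref{lsx} gives
$$\frac1{|K|}\int_{\partial K}h_K(\omega)\log\frac{h_{K'}(\omega)}{h_K(\omega)}\ge\log\frac{\mathcal V(K')}{|K|}.$$
Take $K'=K+rv$ with $r$ small. Since $\int_{\partial K}\omega=0$, the left side is
$$-\frac{r^2}{2|K|}\int_{\partial K}\frac{\ip v\omega^2}{h_K(\omega)}+o(r^2).$$
The right side is
$$\min_\xi\Big(\log\frac1{|K|}\int_Ke^{-\ip\xi x}dx-r\ip\xi v\Big)=-\frac{r^2}2\|v\|_{\Sigma^{-1}}^2+o(r^2).$$
Therefore
\begin{equation}\label{unweighted}
\frac1{|K|}\int_{\partial K}\frac{\ip v\omega^2}{h_K(\omega)}\le\|v\|_{\Sigma^{-1}}^2.
\end{equation}

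In the setting of the lemma write $\rho=e^{-\phi}$, with $\phi$ convex. For large $k$ consider the convex body
$$\{(x,y)\in K\times\R^k:\|y\|\le1-\phi(x)/k\}.$$
Its marginal on $K$ is proportional to $(1-\phi/k)^k$, which converges uniformly to $\rho$. By symmetry in $y$, its covariance is block diagonal. Center this body, apply \eqref{unweighted} to the vector $(v,0)$, and keep only the part of the boundary lying over the facets $F_i$. As $k\to\infty$ we obtain $\sum_im_i\ip v{\omega_i}^2/h_i\le\|v\|_{\Sigma^{-1}}^2$.\qed

\subsubsection{Proof of Lemma \ref{third}}

By affine invariance we may assume that $\pi$ is isotropic. Since $\Var_\mu\le2\Var_\pi$, we have $U\preceq2\,\mathrm{Id}$. One-dimensional marginals of $\pi$ have density at most $1$ \cite[Lemma 5.5]{LV}. Those of $\mu$ thus have density at most $2$, and variance at least $1/48$. Also $\|a\|\le1$, because $|d\mu/d\pi-1|\le1$.

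Fix a unit vector $w$, and put
$$P=\int\ip{x-a}w\,(x-a)(x-a)^T\,d\mu,\qquad\phi(x)=\ip{P(x-a)}{x-a}.$$
By the Cauchy-Schwarz inequality and Theorem \ref{letwin},
$$\|P\|_{HS}^2=\int\ip{x-a}w\,\phi\,d\mu\le2(\Var_\pi\phi)^{1/2}\le2\big(\sqrt8\,\|P\|_{HS}+2\|Pa\|\big)\le10\|P\|_{HS}.$$
Since $R_jw=P\Gamma e_j$ and $\|\Gamma\|_{op}^2\le96$, we get $\sum_j\|R_jw\|_{U^{-1}}^2\le48\cdot96\cdot100$. As $U\succeq\mathrm{Id}/48$, the lemma follows.\qed

\subsubsection{Proof of Lemma \ref{moment}}

Let $R$ be symmetric and let $k+l$ be even. Diagonalizing $\mathcal M$ and using the AM-GM inequality gives $\tr(\mathcal M^kR\mathcal M^lR)\le\tr(\mathcal M^{k+l}R^2)$. By It\^o's formula,
$$\frac d{ds}\EE\tr\mathcal M_s^{2p}\le p(2p-1)\Lambda\,\EE\tr\mathcal M_s^{2p-2}.$$
Integrate this for $p=1,2,3$ in turn.\qed

\subsubsection{Proof of Lemma \ref{ruzsa}}

Let $\square=[0,1]^n$ and $h>0$. Let $I$, respectively $J_0$, consist of the $x\in\mathbb Z^n$ for which $x+\square$ meets $F/h$, respectively $E/h$. Put $J=J_0+\{0,1\}^n$ and $\Lambda_h=\#(I+J)/\#I$. By compactness, $h^n\#I\to1$ and $\limsup\Lambda_h\le\Lambda$ as $h\to0$.

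Take $I'$ from Theorem \ref{plun}. We have $I'+\square+E^{+k}/h\subset I'+J^{+k}+\square$. The Brunn-Minkowski inequality gives
$$(\#I')^{1/n}+|E^{+k}|^{1/n}/h\le\Lambda_h^{k/n}(\#I')^{1/n}.$$
Thus $|E^{+k}|^{1/n}\le(\Lambda_h^{k/n}-1)\,h(\#I)^{1/n}$, and we let $h\to0$.\qed

\subsubsection{Proof of Lemma \ref{split}}

We use the standard construction from semi-discrete optimal transport. Consider the function
$$c\in\R^I\longmapsto\int_B\max_{i\in I}(\ell_i-c_i)+\sum_{i\in I}c_i\,|A\cap\Pi_i|.$$
It is unchanged when a constant is added to all the $c_i$, and it is coercive on $\{\min_ic_i=0\}$. So it has a minimizer $c$. Let $\Pi_i'$ be the set where $\ell_i-c_i$ is maximal among the indices in $I$. The $i$th partial derivative is $|A\cap\Pi_i|-|B\cap\Pi_i'|$, so $B_i=B\cap\Pi_i'$ has the required volume.

On $t\Pi_i+(1-t)\Pi_i'$ the function $\ell_i-(1-t)c_i$ is maximal among the indices in $I$. Hence the subsets $t(A\cap\Pi_i)+(1-t)B_i$ of $tA+(1-t)B$ overlap only in null sets. Adding their volumes proves the lemma.\qed

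\section{Putting it all together: proofs of the main results}

By Proposition \ref{reduction}, in the first three proofs we take $(A,B)$ polytopal with $|A|=|B|=1$. We write $K=\co(A)$.

\begin{proof}[Proof of Theorem \ref{near}]
Let $t\in(0,1)$ and $|K\setminus A|\le\gamma$. We may assume $\delta>0$, and we take $\varepsilon=2\delta/(t(1-t))$. Since $nq=\sqrt{n\varepsilon}$, we have to show that $\alpha(A,B)\le C(nq+\gamma)$. This is trivial unless $nq\le1/24$ and $\gamma\le1/2$, which we now assume.

For $1\le k\le L$ put $J_k=D_{q+k}-D_{q+k-1}$ and $w_k=1/(2k(k+1))$. Put also $J_\infty=X-Y-D_T$. Then
$$Y+D_q=\sum_{k=1}^Lw_k\Big(X-\frac{J_k}{w_k}\Big)+\frac12(X-2J_\infty)+\Big(\frac12-\sum_{k=1}^Lw_k\Big)X.$$
This is a convex combination, and $X\in K$. So if $Y+D_q\notin K$, then one of the points $X-J_k/w_k$ or $X-2J_\infty$ is outside $K$.

Fix $k$ and let $s=q+k$. On $\{\tau>s\}$, the conditional law of $X$ given $\cF_s$ is at most $2\pi_s$, and $J_k$ is $\cF_s$-measurable. Apply Proposition \ref{layer} with $P=J_kJ_k^T/w_k^2$. By the Cauchy-Schwarz inequality and Proposition \ref{stopping}(ii) and (iii),
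\begin{align*}
\PP\big(X-J_k/w_k\notin K,\ \tau>s\big)&\le C\,\EE\Big[\Big(k^2\sqrt{\kappa_s}\,\|J_k\|_{\Sigma_s^{-1}}+k^4\|J_k\|_{\Sigma_s^{-1}}^2\Big)\one_{\tau>s}\Big]\\
&\le Ck^2e^{-k/8}\sqrt{n\varepsilon}+Ck^4\varepsilon.
\end{align*}
The sum over $k\le L$ is at most $Cnq+CL^5nq^2\le Cnq$.

Next we treat $J_\infty$. Proposition \ref{coupling}(iii) gives $\PP(\|J_\infty\|_{Q_T}^2>q)\le\varepsilon/q=nq$. By the choice of $L$ we have $\EE[\kappa_T\one_{\tau>T}]\le2nq^2$, so $\PP(\kappa_T>\frac12,\ \tau>T)\le4nq^2$. If $\kappa_T\le\frac12$, then all eigenvalues of $Q_T\Sigma_T$ lie in $[\frac12,1]$, and $P=4qQ_T^{-1}$ satisfies $\tr(\Sigma_T^{-1}P)\le8nq$. If $\|J_\infty\|_{Q_T}^2\le q$, then $-2J_\infty\in P^{1/2}\mathbb B$. Proposition \ref{layer} therefore yields
$$\PP(X-2J_\infty\notin K,\ \tau>T)\le Cnq+C\sqrt{nq^2\cdot nq}\le Cnq.$$
Combining these bounds with Proposition \ref{stopping}(i), we arrive at
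\begin{equation}\label{exit}
\EE\,\nu_q\big(B\setminus(K-D_q)\big)=\PP(Y+D_q\notin K)\le C(nq+\gamma).
\end{equation}

It remains to replace $\nu_q$ by Lebesgue measure. Let $f$ be the density of $\nu_q$. The squared Hellinger distance is at most the relative entropy, so $\int_B(\sqrt f-1)^2\le\Ent(\nu_q)$. Hence $|E|\le2\nu_q(E)+2\Ent(\nu_q)$ for every measurable $E\subset B$. Since $\EE\Ent(\nu_q)\le nq$, \eqref{exit} gives
$$\EE\,|(B+D_q)\setminus K|\le C(nq+\gamma).$$
Some value $v$ of $D_q$ satisfies the same bound, and then
$$|A\triangle(B+v)|=2|(B+v)\setminus A|\le2|(B+v)\setminus K|+2\gamma\le C(nq+\gamma).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
We keep $\lambda_0$, $\eta_0$ and the terminology from the proof of Proposition \ref{simplex}. By Proposition \ref{hull}(ii), we can choose $d_n$ so that $|K\setminus A|<\eta_0(n+2)^{-n}$.

Let $\sigma_0$ be a simplex of maximal volume spanned by vertices of $K$. By maximality, every point of $K$ has barycentric coordinates in $[-1,1]$ with respect to $\sigma_0$. Hence $|\sigma_0|\ge(n+2)^{-n}|K|$, and $\sigma_0$ is full. Apply Lemma \ref{split} successively to the $n+1$ facet hyperplanes of $\sigma_0$. This produces a balanced pair $(A\cap\sigma_0,B')$ of deficit at most $\delta$. Proposition \ref{simplex} gives
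\begin{equation}\label{inner}
|\sigma_0\setminus A|\le c_n\delta/t.
\end{equation}

Let $o\in A$ be a central point of $\sigma_0$, and put $r=\lambda_0/2$. The points of $o+r(K-o)$ have barycentric coordinates at least $(1-r)\lambda_0-r\ge0$, so this set lies in $\sigma_0$. The simplices $\sigma_F=\co(F\cup\{o\})$, where $F$ runs over the facets of $K$, subdivide $K$ and have their vertices in $A$.

Consider first the $\sigma_F$ in which $A$ has density at least $r^n/2$. By Lemma \ref{split} and Proposition \ref{simplex}, together they contain at most $c_n\delta/t$ of the volume of $K\setminus A$.

For each remaining $\sigma_F$, the set $o+r(\sigma_F-o)\subset\sigma_0\cap\sigma_F$ has volume $r^n|\sigma_F|$, and at least half of it lies outside $A$. So these simplices have total volume at most $2r^{-n}|\sigma_0\setminus A|$. By \eqref{inner}, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
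Put $x=\delta/t$. We may assume $x\le1$. By Theorem \ref{near}, it suffices to show that $|K\setminus A|\le7\sqrt x$.

Theorem \ref{linear} provides $x_n\in(0,1]$ such that $|K\setminus A|\le c_nx\le\sqrt x$ whenever $x\le x_n$. Define $d_n=x_n\,t_0(n,x_n)$, with $t_0$ from Proposition \ref{hull}. If $x>x_n$, then either of the assumptions $t\le d_n$ and $\delta\le d_n$ implies $t\le t_0(n,x_n)$. Proposition \ref{hull}(i) then gives $|K|\le(1+x_n)e^x\le e^{2x}\le1+7x$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{all}]
If $\delta\le d_n$, use Theorem \ref{main}. Otherwise $\alpha(A,B)\le2\le2\sqrt{\delta/(d_nt)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{wulff}]
By the usual approximation of sets of finite perimeter, Reshetnyak's continuity theorem and a rescaling, we may assume that $E$ is compact with smooth boundary. Then $|E+rK|=|E|+rP_K(E)+o(r)$ as $r\to0$. Hence
$$\frac{|tK+(1-t)E|}{|K|}=1+nt\Big(\frac{P_K(E)}{n|K|}-1\Big)+o(t).$$
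Apply Theorem \ref{near} with $\gamma=0$ and let $t\to0$.
\end{proof}

\end{document}
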